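\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\FF{{\mathbb F}}
\def\ii{{\mathrm i}}
\def\mm{{\mathfrak m}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Anti-plurigenera and collapsed limits]{K\"ahler-Einstein log del Pezzo surfaces, \\ anti-plurigenera and collapsed limits}
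\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32Q20, 53C23, 14J26}

\begin{document}

\begin{abstract}
We determine the dimension of every measured Gromov-Hausdorff limit of K\"ahler-Einstein log del Pezzo surfaces, assuming no bound on volume, topology or singularities. If the volume tends to zero, then the limit is three-dimensional precisely when a fixed multiple of the anticanonical divisor keeps moving in a pencil. Otherwise it is two-dimensional or an interval, and the growth of a $j$-invariant decides which. Both of the latter possibilities occur in the series of Johnson and Koll\'ar.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{K\"ahler-Einstein orbifold surface} we mean a compact complex orbifold of dimension two with a K\"ahler form $\omega$ such that $\mathrm{Ric}(\omega)=\omega$. It is given by a projective surface $X$ with quotient singularities and a branch divisor $\Delta=\sum(1-1/m_k)\Delta_k$, and $L:=-(K_X+\Delta)$ is ample. For $\Delta=0$ these are the K\"ahler-Einstein log del Pezzo surfaces. The basic numerical invariants are the \emph{degree} and the \emph{anti-plurigenera}
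\[
V(X) := L^2, \qquad\qquad P_m(X) := h^0(X,\lfloor mL\rfloor).
\]
Up to a universal factor, the degree is the Riemannian volume. The smooth examples were determined by Tian~\cite{Ti}. The singular ones form infinitely many families; see~\cite{JK,LP} for infinite series. H\"attig, Hausen and S\"u\ss~\cite{HHS} explore this unbounded class by listing the members with a $\CC^*$-action under various bounds on the singularities.

A natural question is what the metrics look like once we leave every such finite list. Any sequence of K\"ahler-Einstein orbifold surfaces subconverges to a compact metric measure space $Z$, which has a well defined essential dimension $\dim Z$. If the degree stays bounded from below, then $Z$ is again an algebraic surface. This non-collapsed theory is well developed and underlies the compact moduli spaces of del Pezzo surfaces~\cite{Ti,DS,OSS}. If the degree tends to zero, then the metrics collapse and much less is known. The work of Cheeger and Tian~\cite{CT} on collapsed Einstein four-manifolds needs a bound on the Euler number, which is not available here. For K3 surfaces, Sun and Zhang~\cite{SZ} classified the collapsed limits, and Odaka and Oshima~\cite{OO} related them to periods. In positive curvature, the closest earlier result is due to Biquard and Guenancia~\cite{BG}: on a fixed Fano manifold, the K\"ahler-Einstein metrics with small cone angle along a fixed smooth anticanonical divisor collapse to an interval. For recent collapsing families of non-K\"ahler positive Einstein metrics see~\cite{Oz}.

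In this article we compute $\dim Z$ for arbitrary sequences in terms of algebraic geometry. Call a sequence $X_i$ \emph{sparse} if for every $m$ we have $P_m(X_i)\le 1$ for almost all $i$. One more invariant is needed for such sequences. There is a universal $N$ such that every $(X,\Delta)$ has an \emph{$N$-complement}, that is, a divisor $D\ge\Delta$ with $(X,D)$ log canonical and $N(K_X+D)\sim 0$. For almost all members of a sparse sequence $D$ is unique, and we will see that there are two possibilities. Either $(X,D)$ has infinitely many log canonical places, and we set $j(X):=\infty$. Or it has exactly one. Then this curve, with its different, has an elliptic curve as its index one cover, and $j(X)$ denotes the $j$-invariant of the latter.

\begin{theorem}
\label{thm:main1}
Let K\"ahler-Einstein orbifold surfaces $X_i$, with their normalized volume measures, converge to $Z$ in the measured Gromov-Hausdorff sense. Then the essential dimension of $Z$ is given as follows.

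\medskip

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{l|c}
the sequence $X_i$ & $\dim Z$
\\ \hline
$V(X_i)\not\to 0$ & $4$
\\ \hline
$V(X_i)\to 0$, not sparse & $3$
\\ \hline
sparse, $\sqrt{V(X_i)}\,\log(2+|j(X_i)|)\not\to 0$ & $2$
\\ \hline
sparse, $\sqrt{V(X_i)}\,\log(2+|j(X_i)|)\to 0$ & $1$
\end{tabular}
\end{center}

\medskip

\noindent
Exactly one row applies, and in the last case $Z$ is an interval.
\end{theorem}

Thus a three-dimensional limit forces an anti-pluricanonical pencil of bounded degree. This is a collapsed counterpart of the partial $C^0$-estimate of~\cite{Ti,DS}, by which a four-dimensional limit forces an anti-pluricanonical embedding of bounded degree.

Our second result concerns the two settings of~\cite{HHS}. Recall that the \emph{anticanonical link} $S_X$, the unit circle bundle of the orbifold canonical bundle, carries a Sasaki-Einstein metric induced by $\omega$.

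\begin{theorem}
\label{thm:main2}
Let $X_i\to Z$ be as in Theorem~\ref{thm:main1}.
\begin{enumerate}
\item
If every $X_i$ admits an effective $\CC^*$-action, then $\dim Z\ge 2$, with equality if and only if the sequence is sparse.
\item
Every limit of the Sasaki-Einstein links $S_{X_i}$ has dimension $\dim Z+1$.
\end{enumerate}
\end{theorem}

The proof of Theorem~\ref{thm:main1} uses neither curvature estimates nor gluing. A pencil of bounded degree yields three independent functions on $Z$; see Section~\ref{sec:pencil}. The main work lies in the sparse case. Theorem~\ref{thm:charts} shows that $X$ is then dominated, with bounded degree, by the product of $\CC^*$ with $\CC^*$ or an elliptic curve. The coordinate curves have small $L$-degree, and the product of these degrees is at most a constant times $V(X)$. Theorem~\ref{thm:collapse} reads off $\dim Z$ from such a chart.

Two ingredients have precursors. Bounded complements were used for metric estimates by Collins, Jafferis, Vafa, Xu and Yau~\cite{CJVXY}. Controlling distance functions by cohomological bounds on the K\"ahler form goes back to Demailly, Peternell and Schneider~\cite{DPS}, and Li and Tosatti~\cite{LT} did this in logarithmic charts of degenerating Calabi-Yau manifolds.

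\begin{remark}
We determine the dimension of $Z$, not its isometry type. By Riemann-Roch and Kawamata-Viehweg vanishing, the $P_m$ of a log del Pezzo surface depend only on the degree and the singularities. So these discrete data tell whether $\dim Z$ is four, three or smaller.
\end{remark}

They do not distinguish the last two rows. The only infinite series of quasismooth anticanonical hypersurfaces in weighted projective three-spaces, found by Johnson and Koll\'ar~\cite{JK}, shows this. It also shows that collapsing to an interval needs no branch divisor.

\begin{theorem}
\label{thm:JK}
For $k\ge1$, let $f_k$ be a binary quartic with distinct roots, $j_k$ the $j$-invariant of the elliptic curve $\eta^2=f_k(y,z)$ and
\[
X_k := V\bigl(t^2x+f_k(y,z)+x^{4k+2}\bigr) \subseteq \PP_{2,\,2k+1,\,2k+1,\,4k+1}.
\]
If $k^{-1}\log(2+|j_k|)$ tends to zero, then every limit of the K\"ahler-Einstein surfaces $X_k$ for $k\to\infty$ is an interval. If it stays away from zero, then every such limit has dimension two.
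\end{theorem}

These surfaces are our running example; see Examples~\ref{ex:1} and~\ref{ex:2}.

\tableofcontents

\section{K\"ahler-Einstein orbifolds and their limits}
\label{sec:background}

We fix notation and state the results from the literature that enter the proofs. For the minimal model program (MMP) and the terms klt, plt, dlt, lc we refer to~\cite{Ko}.

Throughout we consider sequences $X_i$ and mostly drop the index. Assertions are meant for almost all $i$, arrows refer to $i\to\infty$, and $C$ denotes positive constants independent of $i$. Pullbacks of $L$ are again denoted by $L$, and $V:=V(X)$.

The surface $X$ is rational and of Fano type. So one can run an MMP for any divisor, and pseudoeffective $\QQ$-divisors are $\QQ$-linearly equivalent to effective ones. For a prime divisor $E$ on or over $X$, let $A(E)$ be its log discrepancy with respect to $(X,\Delta)$, and set $a:=\min_E A(E)$.

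\begin{theorem}
\label{thm:alg}
Let $(X,\Delta)$ be a K\"ahler-Einstein orbifold surface.
\begin{enumerate}
\item
See~\cite{Be,FO,BJ}. The pair is K-semistable, and hence $\ord_E(B)\le 3A(E)$ holds for all $E$ and all effective $\QQ$-divisors $B\equiv L$.
\item
See~\cite{Al}. For $\delta>0$, the pairs with $a\ge\delta$ form a bounded family.
\item
See~\cite{Sh} and~\cite[Thm.~1.7]{Bi}. Given $q\ge1$, there is an $m$ with the following property. If $(Y,B)$ is an lc surface of Fano type, $-(K_Y+B)$ is nef and every coefficient of $B$ is $1/q$ or of the form $1-1/n$, then $(Y,B)$ has an $m$-complement $B^+\ge B$.
\item
See~\cite[Thm.~4]{FFMP}. If $(X,\Delta)$ has a complement with infinitely many lc places, that is, of coregularity zero, then it has a $2$-complement.
\end{enumerate}
\end{theorem}

\begin{construction}
\label{constr:compl}
Fix an even $N$ such that every $(X,\Delta)$ has an $N$-complement $D$. Then $\Theta:=D-\Delta$ is effective and $\Theta\equiv L$. The log discrepancies of $(X,D)$ are
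\[
A_D(E) = A(E)-\ord_E(\Theta) \in \tfrac1N\ZZ_{\ge0}.
\]
Let $\sigma$ be a rational $N$-canonical form with divisor $-ND$. Its inverse $s$ is a holomorphic section of the $N$-th power of the orbifold anticanonical bundle, with divisor $N\Theta$. The normalized volume measure $\mu$ of $X$ satisfies
\[
\mu = \mathrm{const}\cdot e^{-\rho}\,|\sigma|^{2/N},
\qquad
\rho := -\tfrac1N\log|s|^2,
\qquad
\ii\partial\bar\partial\rho = \omega-2\pi[\Theta].
\]
Here $|s|$ is the norm given by $\omega$ and $|\sigma|^{2/N}$ is the volume form given by $\sigma$.
\end{construction}

\begin{remark}
\label{rem:types}
Let the sequence be sparse. Then $D$ is the only $N$-complement. Moreover $a\to0$, because in a bounded family a fixed multiple of $L$ is very ample. As soon as $a<1/N$, any $E$ with $A(E)=a$ is an lc place of $(X,D)$.

Let $(X_1,D_1)\to(X,D)$ be a $\QQ$-factorial dlt modification. If two components of $\lfloor D_1\rfloor$ meet, then there are infinitely many lc places and we call $X$ \emph{nodal}. Otherwise $(X_1,D_1)$ is plt and we call $X$ \emph{elliptic}.
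\end{remark}

\begin{example}
\label{ex:1}
The surfaces $X_k$ of Theorem~\ref{thm:JK} are well formed and quasismooth with $L=\mathcal O(1)$, and they are K\"ahler-Einstein by~\cite{JK}. Their degree is
\[
V(X_k) = \frac{2}{(2k+1)(4k+1)}.
\]
Every monomial of degree at most $2k$ is a power of $x$. So the sequence is sparse and $D=\frac12\ddiv(x)$. The curve $V(x)$ consists of four quasismooth components, meeting only in $[0,0,0,1]$. Near that point, $X_k$ is the quotient of the $(y,z)$-plane by scalars of order $4k+1$, and $x$ is a unit times $f_k(y,z)$. Thus the exceptional curve $E\cong\PP_1$ over this point is the only lc place, and $X_k$ is elliptic. The different on $E$ is $\frac12\ddiv(f_k)$.
\end{example}

We turn to the metric side. A compact Riemannian orbifold of dimension $n$ with $\mathrm{Ric}\ge K$ is an $\mathrm{RCD}(K,n)$ space~\cite{BKMR}. Thus $(X,\mu)$ satisfies a Sobolev inequality with a universal constant and the Poincar\'e inequality
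\[
\Var(f) := \int f^2\,d\mu-\Bigl(\int f\,d\mu\Bigr)^2 \le \int|\nabla f|^2\,d\mu .
\]
If $(X_i,\mu_i)$ converges to $(Z,\mm)$, then we regard all these spaces as subspaces of one compact metric space $\mathcal Z$, in which $\mu_i\to\mm$ weakly.

\begin{theorem}
\label{thm:rcd}
Let $(Z,\mm)$ be a limit of K\"ahler-Einstein orbifold surfaces $X_i$.
\begin{enumerate}
\item
See~\cite{MN,BS,AHT}. There is an integer $k=\dim Z$ such that $\mm$ is concentrated on countably many bi-Lipschitz images of subsets of $\RR^k$ and is absolutely continuous with respect to the Hausdorff measure $\mathcal H^k$. For almost every $z$, the ratio $\mm(B_r(z))/r^k$ has a finite positive limit as $r\to0$.
\item
See~\cite{Ch,GP}. Every function in $H^{1,2}(Z)$ is Lipschitz on each of countably many sets covering almost all of $Z$. The gradients of any $k+1$ such functions are linearly dependent almost everywhere.
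\item
See~\cite[Thm.~1.2]{DG}. If $V(X_i)\to0$, then $\dim Z\le3$. Otherwise $\dim Z=4$.
\item
See~\cite{GMS,AH}. Finitely many functions on $X_i$ which are uniformly bounded in $L^\infty$ and $H^{1,2}$ subconverge in $L^2$ to functions in $H^{1,2}(Z)$; in particular their joint distributions converge. If the gradients and Laplacians are uniformly bounded, then the joint distributions of the scalar products of the gradients converge as well.
\end{enumerate}
Assertion~(i) holds equally for limits of Sasaki-Einstein orbifolds.
\end{theorem}

\section{A pencil lemma}
\label{sec:pencil}

A pencil of bounded degree provides three real functions: a complex coordinate on its base and the length of a section. We show that they remain independent in the limit.

\begin{lemma}
\label{lem:moser}
Fix $m$. Every $s\in H^0(X,\lfloor mL\rfloor)$ with $\int|s|^2d\mu=1$ satisfies $|s|\le C$ and $|\nabla s|\le C$.
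\end{lemma}

\begin{proof}
The Bochner formulas in the proof of~\cite[Prop.~2.1]{DS} bound the Laplacians of $|s|$ and $|\nabla s|$ from below by $-C|s|$ and $-C|\nabla s|$. Now apply Moser iteration with the Sobolev inequality of $(X,\mu)$.
\end{proof}

\begin{proposition}
\label{prop:pencil}
If $P_m(X_i)\ge2$ for a fixed $m$ and all $i$, then $\dim Z\ge3$.
\end{proposition}

\begin{proof}
Take $s,t\in H^0(X,\lfloor mL\rfloor)$, orthonormal in $L^2(\mu)$, and set
\[
u := |s|^2,\qquad w := t/s,\qquad f := uw = \langle t,s\rangle,\qquad I := \int u^6|dw|^2\,d\mu .
\]
By Lemma~\ref{lem:moser}, the functions $u$ and $f$ are uniformly bounded together with their gradients and Laplacians.

\medskip

\noindent
\emph{Step 1.} We show $I\ge C^{-1}$. For $0<\delta<1$, set $\chi:=(u/\sup u)^{\delta/2}$. For $\eta>0$, the Laplacian of $\log(u+\eta)$ is at least $-C$. We multiply this inequality by $(u+\eta)^\delta$, integrate by parts and let $\eta\to0$. This gives
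\[
\int|\nabla\chi|^2\,d\mu \le C\delta
\]
with $C$ independent of $\delta$. Since $\int u\,d\mu=1$ and $u\le C$, the set $\{u\ge1/2\}$ has measure at least $C^{-1}$, and on it we have $1-\chi\le C\delta$. So the Poincar\'e inequality yields $\int(1-\chi)^2d\mu\le C\delta$.

Regard $\varphi:=[s,t]$ as a map to the unit sphere in $\RR^3$. Let $M$ be the movable part of the pencil. Then
\[
\int|d\varphi|^2\,d\mu = \mathrm{const}\cdot\frac{L\cdot M}{V} \le C.
\]
Using $|d\varphi|\le C|dw|$ and H\"older's inequality, we obtain $\int\chi^2|d\varphi|^2d\mu\le CI^{\delta/6}$.

Suppose $I^{\delta/6}\le\delta$. Then $\chi\varphi$ has energy at most $C\delta$. By the Poincar\'e inequality, there is a point $p$ of the sphere with $\int|\varphi-p|^2d\mu\le C\delta$. A section $s_p$ of the pencil of unit $L^2$-norm corresponding to $p$ satisfies
\[
|s_p|^2 = \tfrac14\,(|s|^2+|t|^2)\,|\varphi-p|^2 .
\]
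Hence $1\le C\delta$. For a fixed small $\delta$ this is false, and thus $I>\delta^{6/\delta}$.

\medskip

\noindent
\emph{Step 2.} The form $u^2dw$ is smooth on the orbifold, and $\ii\partial\bar\partial\log u=-m\omega$ holds where $u>0$. Stokes' theorem for the smooth form $u^5\,\bar\partial u\wedge dw\wedge d\bar w$ gives
\[
m\int u^6\,\omega\wedge\ii\,dw\wedge d\bar w
=
6\int u^4\,\ii\,\partial u\wedge\bar\partial u\wedge\ii\,dw\wedge d\bar w .
\]
Let $b$ be the length of the component of $du$ orthogonal to $dw$ and $d\bar w$. As $u$ and $b$ are bounded, we conclude
\[
I \le C\int u^4b^2|dw|^2\,d\mu \le C\int u^2b\,|dw|^2\,d\mu \le C\int|du\wedge df\wedge d\bar f|\,d\mu .
\]
So the Gram determinant of the gradients of $u$, $\re f$, $\im f$ has integral at least $C^{-1}$. By Theorem~\ref{thm:rcd}~(iv) the same holds for the limit functions on $Z$, and Theorem~\ref{thm:rcd}~(ii) gives the assertion.
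\end{proof}

\section{Constructing product charts}
\label{sec:charts}

In this section the sequence is sparse. We construct coordinates in which $\sigma$ is constant and control the degrees of the coordinate curves. The K\"ahler-Einstein condition enters only through Theorem~\ref{thm:alg}~(i).

\begin{definition}
A \emph{flat curve} is a quotient $\Gamma=\CC/\Lambda$ of one of two kinds. Either $\Lambda=2\pi\ii\ZZ$; then $\Gamma\cong\CC^*$ and its \emph{length} is $\ell:=\infty$. Or $\Lambda=2\pi\ii\ZZ+(\ell+\ii\vartheta)\ZZ$ is a lattice with $\ell>0$ having $2\pi\ii$ as a shortest vector; then $\Gamma$ is an elliptic curve of \emph{length} $\ell\ge\sqrt3\pi$.

A \emph{product chart of size $(\varepsilon_1,\varepsilon_2)$} for $X$ is a dominant rational map $p\colon\Gamma_1\times\Gamma_2\dashrightarrow X$, where the $\Gamma_l$ are flat curves with coordinates $\zeta_l$, such that
\begin{enumerate}
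\item
$p^*\sigma$ is a constant multiple of $(d\zeta_1\wedge d\zeta_2)^{\otimes N}$,
\item
for $l=1,2$ and a general value of the other coordinate, the induced morphism from the smooth completion of $\Gamma_l$ to $X$ has $L$-degree at most $\varepsilon_l$.
\end{enumerate}
\end{definition}

\begin{theorem}
\label{thm:charts}
A sparse sequence satisfies $V\to0$. Almost all of its members admit product charts of degree at most $12$ with
\[
\Gamma_1=\CC^*,\qquad \varepsilon_1\to0,\qquad\varepsilon_2\to0,\qquad \varepsilon_1\varepsilon_2\le CV.
\]
If $X$ is nodal, then $\Gamma_2=\CC^*$. If $X$ is elliptic, then $(X,D)$ has a unique lc place $E$, the curve $\Gamma_2$ is elliptic and is the index one cover of $(E,\Diff)$, and $\varepsilon_2=C\sqrt V$.
\end{theorem}

The proof is given after some preparations. The first lemma is the form in which we use sparseness.

\begin{lemma}
\label{lem:moving}
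Let $F\subseteq X$ be a prime divisor with $h^0(X,F)\ge2$ which is not a component of $\Delta$. If $b\ge0$ and $L-bF$ is pseudoeffective, then $b\to0$.
\end{lemma}

\begin{proof}
Otherwise there is an integer $q\ge2$ such that, along a subsequence, $L\equiv\frac4qF+R$ with $R\ge0$. By Theorem~\ref{thm:alg}~(i), the pair $(X,\Delta+\frac1qF+\frac14R)$ is klt. Its anti-log canonical class $\frac34L$ is ample. So there is a klt boundary $B\ge\Delta+\frac1qF$ with $K_X+B\equiv0$.

Let $g\colon X\to X'$ be an MMP for $L-\frac1qF$. Then $(X',g_*B)$ is klt, and Theorem~\ref{thm:alg}~(iii) applies to $(X',g_*(\Delta+\frac1qF))$. Hence $\lfloor m\,g_*(L-\frac1qF)\rfloor$ has a non-zero section for a fixed multiple $m$ of $q$. Since $L-\frac1qF\ge g^*g_*(L-\frac1qF)$, so has $\lfloor mL\rfloor-\frac mqF$. This gives $P_m\ge2$, a contradiction.
\end{proof}

\begin{construction}
\label{constr:adjoint}
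Let $W\to X$ be a generically finite morphism of degree $k\le2$ from a smooth projective rational surface. Assume that $D_W:=-\frac1N\ddiv_W(\sigma)$ is effective. Then $(W,D_W)$ is lc and $K_W+D_W\equiv0$. Set
\[
\tau := \min\{t>0;\ K_W+tL\text{ is pseudoeffective}\}.
\]
Then $K+\tau L$ is pseudoeffective on every $\QQ$-factorial surface birational to $W$ and mapping to $X$.

As $L$ is nef, an MMP for $K_W+\tau L$ contracts only $(-1)$-curves. On its output, the divisor is nef and not big, and it is semiample by the base point free theorem. So it is numerically trivial or a positive multiple of the fibre of a conic bundle. Contracting further, in the second case within the fibres, we obtain a birational morphism $f\colon W\to W_0$ onto $\PP_2$ or a Hirzebruch surface $\FF_e$ with
\[
\tau f_*L \equiv -K_{W_0}+cF,
\qquad\qquad
K_W+\tau L \equiv cF+R .
\]
Here $F$ is a fibre of the ruling, $c\ge0$ with $c=0$ for $\PP_2$, and $R$ is effective. If $c>0$, then $R$ is vertical and $\tau L\cdot F=2$. Since $f_*L$ is nef, we have $e\le c+2$.
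\end{construction}

\begin{lemma}
\label{lem:adjoint}
In Construction~\ref{constr:adjoint} we have
\[
\frac1\tau\le6a,\qquad\qquad \frac c\tau\to0,\qquad\qquad 2c \le k\tau^2V \le 9+4c .
\]
In particular, $\tau\to\infty$ and $\tau V\to0$.
\end{lemma}

\begin{proof}
Take $E$ with $A(E)=a$ and a divisor $\hat E$ over $W$ lying above $E$. It is an lc place of $(W,D_W)$. Let $W'\to W$ extract only $\hat E$, or be the identity if $\hat E\subseteq W$. Then $K_{W'}+\tau L\equiv\tau L-D_{W'}$ is pseudoeffective and $D_{W'}\ge\hat E$. So for rational $t>\tau$, there is an effective divisor $\sim_\QQ tL$ on $W'$ containing $\hat E$ with coefficient at least one. Its norm is an effective divisor $\sim_\QQ ktL$ on $X$ of order at least one along $E$. Theorem~\ref{thm:alg}~(i) gives $1\le3kta$, and the first claim follows.

Next, $\tau L\equiv cF+R+D_W$. Pushing forward and applying Lemma~\ref{lem:moving} to the image of a general fibre gives $c/\tau\to0$. Intersecting with $\tau L$ gives $k\tau^2V\ge2c$. Finally, $k\tau^2V\le(\tau f_*L)^2\le9+4c$.
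\end{proof}

Let $Y\to X$ be the minimal resolution. Then $K_Y+\Delta_Y\equiv-L$ with $\Delta_Y\ge0$, and $D_Y=\Delta_Y+\Theta_Y$, where $\Theta_Y$ is the pullback of $\Theta$. Thus $-K_Y$ is big and Construction~\ref{constr:adjoint} applies to $W=Y$. In particular $V\to0$.

\begin{lemma}
\label{lem:volume}
We have $a^2\le CV$.
\end{lemma}

\begin{proof}
We use Construction~\ref{constr:adjoint} for $W=Y$ and show $\tau^2V\ge1/12$ and $a\le C/\tau$.

\medskip

\noindent
\emph{Step 1.} An MMP for $K_Y+2\tau L$ ends with a smooth surface. Let $K$ be its canonical class and $M$ the image of $K_Y+2\tau L$. Then $-K$ is big, $M$ and $M-K$ are nef, and $M+K$ is pseudoeffective. Hence
\[
K^2\le\vol(-K)\le M^2,\qquad -K\cdot M\le M^2,\qquad 0\le(M-K)^2\le3M^2+K^2 .
\]
Assume $M^2<1/3$. Then the integer $K^2$ is zero, and so the big divisor $-K$ is not nef. Take a curve $G$ with $b:=K\cdot G\ge1$. Then $G^2=-n$ with $0<n\le b+2$. The negative part of the Zariski decomposition of $-K$ contains $\frac bnG$. Therefore
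\[
M^2 \ge \vol(-K) \ge \Bigl(K+\frac bnG\Bigr)^2 = \frac{b^2}{n} \ge \frac13,
\]
a contradiction. We conclude $1/3\le M^2=\vol(K_Y+2\tau L)\le4\tau^2V$.

\medskip

\noindent
\emph{Step 2.} Let $c\le2N$. Then there are finitely many possibilities for $W_0$, and $Nf_*D_Y$ belongs to $|-NK_{W_0}|$. Resolve these pairs simultaneously over finitely many strata. This shows that $(W_0,f_*D_Y)$, which is crepant to $(X,D)$, has an lc place $E$ whose log discrepancy with respect to $(W_0,0)$ is at most $C$. The effective divisor $f_*\Theta_Y\equiv(-K_{W_0}+cF)/\tau$ has multiplicity at most $C/\tau$ at every point. Since $\Theta_Y$ is nef, we have $\Theta_Y\le f^*f_*\Theta_Y$. Thus
\[
a \le A(E) = \ord_E(\Theta) \le \ord_E(f_*\Theta_Y) \le C/\tau .
\]

\medskip

\noindent
\emph{Step 3.} Let $c>2N$. Because of $\Theta_Y\cdot F=2/\tau$, there is a horizontal component $H$ of $\Theta_Y$, and its coefficient $\vartheta$ is at most $2/\tau$. As $A(H)=A_D(H)+\vartheta$, it suffices to show $A_D(H)<1/N$, for then $A_D(H)=0$.

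If $H$ is not exceptional over $X$, then $A(H)=1/n$ with an integer $n$. Here $A_D(H)\ge1/N$ would imply $n<N$ and $\vartheta\ge1/N^2$, contradicting $\tau\to\infty$.

If $H$ is exceptional, then $H\cong\PP_1$ and $L\cdot H=0$. So $K_Y\cdot H=(cF+R)\cdot H\ge c$. With the coefficient $d=1-A_D(H)$ of $H$ in $D_Y$, adjunction gives
\[
0 = (K_Y+D_Y)\cdot H \ge K_Y\cdot H+dH^2 = (1-d)\,K_Y\cdot H-2d .
\]
Thus $A_D(H)\le2/c<1/N$.
\end{proof}

\begin{lemma}
\label{lem:ruled}
Let $W_0$ be $\PP_2$ or $\FF_e$ and let $M\equiv-K_{W_0}+cF$ be nef, where $c\ge0$ and $c=0$ for $\PP_2$. Let $\Omega$ be a rational $2$-form with divisor $-D_0$, where $D_0$ is a smooth elliptic curve or a cycle of rational curves. Set $\Gamma_2:=D_0$ or $\Gamma_2:=\CC^*$ accordingly. Then there is a dominant map $\CC^*\times\Gamma_2\dashrightarrow W_0$ of degree at most two which pulls back $\Omega$ to a constant multiple of $d\zeta_1\wedge d\zeta_2$, and whose general coordinate curves have $M$-degree at most $3$ and $21+4c$, respectively.
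\end{lemma}

\begin{proof}
In the case of $\PP_2$, blow up a smooth point of $D_0$ and pull back $M$ and $\Omega$. Then we always have a ruling, with $M\cdot F\le3$ and $M\cdot D_0\le9+2c$. Let $\bar\Gamma$ be the normalization of a horizontal component of $D_0$. Removing the preimages of the nodes leaves $\Gamma_2$, and the residue of $\Omega$ on it is a constant multiple of $d\zeta_2$.

Pull back the ruling along $\bar\Gamma\to\PP_1$. Since $D_0\cdot F=2$, the horizontal part of $D_0$ becomes a sum of two distinct sections $S_0$, $S_\infty$. Their difference is linearly equivalent to the pullback of a divisor on $\bar\Gamma$, which we may assume to be of non-negative degree. As $\bar\Gamma$ has genus at most one, this class becomes effective after adding a point. So there is a rational function $z$ with
\[
\ddiv(z) = S_0+F_0-S_\infty-F',
\]
where $F_0$ is a fibre and $F'$ is an effective sum of fibres.

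Together with the projection, $z=e^{\zeta_1}$ is a birational map onto $\CC^*\times\Gamma_2$. The horizontal part of the divisor of $\Omega$ is $-S_0-S_\infty$. Hence $\Omega=d\zeta_1\wedge\eta$ with a $1$-form $\eta$ on $\bar\Gamma$. Taking the residue along the tautological section shows that $\eta$ is a constant multiple of $d\zeta_2$. The first coordinate curves are fibres. The second ones are contained in members of $|S_0+F_0|$, and so have $M$-degree at most $2M\cdot D_0+3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:charts}]
We will use repeatedly that a nef divisor is at most the pullback of its push forward under a birational morphism. So pushing forward can only increase degrees on general coordinate curves.

\medskip

\noindent
\emph{The nodal case.} By Theorem~\ref{thm:alg}~(iv) and uniqueness, $D$ is a $2$-complement. So we may write $\sigma=\sigma_0^{N/2}$ with a $2$-canonical form $\sigma_0$. Normalize $Y$ in the field obtained by adjoining $\Omega:=\sqrt{\sigma_0}$, and let $W$ be the minimal resolution of the result.

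The cover is branched exactly along the components of $D_Y$ with coefficient $1/2$, and above these $\Omega$ has neither zeros nor poles. Passing to a minimal resolution keeps a crepant boundary effective. So $D_W=-\ddiv(\Omega)$ is effective, and being lc and integral, it is a reduced nodal curve. It has a node, because there are infinitely many lc places. By adjunction, the connected component containing this node is a cycle of rational curves. An irrational ruled surface contains no such cycle. Hence $W$ is rational and the anticanonical curve $D_W$ is connected.

Apply Construction~\ref{constr:adjoint} to $W$, and then Lemma~\ref{lem:ruled} to the cycle $D_0=f_*D_W$ and $M=\tau f_*L$. We obtain a product chart of degree at most four and size $\varepsilon_1=3/\tau$, $\varepsilon_2=(21+4c)/\tau$. By Lemmas~\ref{lem:adjoint} and~\ref{lem:volume}, both numbers tend to zero and
\[
\varepsilon_1\varepsilon_2 \le C\,\frac{1+c}{\tau^2} \le C(a^2+V) \le CV .
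\]

\medskip

\noindent
\emph{The elliptic case.} On the plt model of Remark~\ref{rem:types}, write $D_1=S+\Delta_1+G$. Here $S=\lfloor D_1\rfloor$, and $\Delta_1$, $G$ are the parts of the strict transforms of $\Delta$, $\Theta$ not supported in $S$. The pullback of $\Theta$ is
\[
\Theta_1 = G+\sum_{E\subseteq S}A(E)\,E .
\]
The surface $X_1$ is of Fano type, as only lc places were extracted. Let $g\colon X_1\to X_2$ be an MMP for $G$. It contracts only components of $G$. So $(X_2,g_*D_1)$ is plt, and the components of $S$ remain disjoint.

We claim $g_*G=0$. The divisor $P:=g^*g_*G$ is nef and $P\le G\le\Theta_1$. With the threshold $\tau$ of $Y$, the class $\tau L-D_1\equiv K_{X_1}+\tau L$ is pseudoeffective. Thus, for every component $E$ of $S$,
\[
0 \le P\cdot E \le P\cdot D_1 \le \tau\,P\cdot L \le \tau V \to 0 .
\]
On the other hand, adjunction on $X_2$ gives
\[
P\cdot E = g_*G\cdot E = -\deg\bigl(K_E+\Diff_E(g_*\Delta_1)\bigr).
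\]
The coefficients of this different are of the form $1-1/n$. So the right hand side is zero or at least $1/42$. We conclude that $g_*G$ is disjoint from $S$. But $g_*\Theta_1$ is nef and big and therefore has connected support. Hence $g_*G=0$ and $S=E$ is irreducible. Thus $E$ is the only lc place, $A(E)=a$ and $g_*L\equiv aE$.

Write $\sigma=\sigma_0^{N/n}$ with an $n$-canonical form $\sigma_0$ and $n$ minimal. Adjoining $\Omega:=\sigma_0^{1/n}$ defines a cyclic cover of $X_2$ of degree $n$. It is ramified to order $m$ along a curve with coefficient $1-1/m$ in $g_*\Delta_1$ and along no other curves. So $\Omega$ has a simple pole along the preimage $\tilde E$ of $E$ and no further zeros or poles, and the cover is plt.

On its minimal resolution $W$, the exceptional curves occur in $-\ddiv(\Omega)$ with integral coefficients in $[0,1)$. Hence $K_W+\tilde E\sim0$, and the exceptional curves do not meet $\tilde E$. Thus $\tilde E$ is the pullback of $E$ and is nef and big. So $W$ is a weak del Pezzo surface and $\tilde E$ is a smooth elliptic curve. The Galois group acts faithfully on the residue of $\Omega$. Hence $n\le6$ and $\tilde E\to E$ is the index one cover of $(E,\Diff)$.

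Choose a birational morphism from $W$ onto $\PP_2$ or some $\FF_e$ and apply Lemma~\ref{lem:ruled} with $c=0$. Since $g_*L$ pulls back to $-aK_W$, we obtain a product chart with $\Gamma_2=\tilde E$ of degree at most $12$ and size $(3a,21a)$. By Lemma~\ref{lem:volume}, it is also of size $(C\sqrt V,C\sqrt V)$.
\end{proof}

\begin{example}
\label{ex:2}
We continue Example~\ref{ex:1}. The index one cover of $(E,\frac12\ddiv(f_k))$ is the curve $\eta^2=f_k(y,z)$. So $j(X_k)=j_k$, and $X_k$ has a product chart of size $(C/k,C/k)$ with this curve as its second factor.
\end{example}

\section{Collapsing along product charts}
\label{sec:collapse}

We compute the dimension of the limit from product charts. Since the dimension of $Z$ is constant almost everywhere, it suffices to understand one region of definite measure. We locate such a region with the Poincar\'e inequality and then show that it converges to a Sobolev image of a cube.

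\begin{theorem}
\label{thm:collapse}
Let $X_i\to Z$. Assume that the $X_i$ have product charts of bounded degree with $\varepsilon_1,\varepsilon_2\to0$ and $\varepsilon_1\varepsilon_2\le CV$. Let $\ell_l$ be the length of $\Gamma_l$, and assume that $\varepsilon_l\ell_l$ converges in $[0,\infty]$ for $l=1,2$. Then
\[
\dim Z = \#\{l;\ \lim\varepsilon_l\ell_l>0\}.
\]
\end{theorem}

We work under these assumptions for the rest of the section and may take the degree $d$ of $p$ to be constant. Call $l$ \emph{long} if $\lim\varepsilon_l\ell_l>0$ and \emph{short} otherwise, and let $r$ be the number of long indices. Multiplying $\varepsilon_l$ by a constant, we achieve $\varepsilon_l\ell_l\ge2$ for long $l$. Then
\[
x_l := \varepsilon_l\re\zeta_l
\]
takes values in a line or in a circle of length at least two. Let $\nu:=p^*\mu$. This measure has mass $d$, and by Construction~\ref{constr:compl} it is a constant times $e^{-\rho\circ p}$ times Lebesgue measure. The diagonal coefficient $\omega_{ll}$ of $p^*\omega$ has integral at most $C\varepsilon_l$ over almost every coordinate curve $\Gamma_l$.

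\begin{lemma}
\label{lem:energy}
Let $l$ be long and $\chi$ a bounded Lipschitz function of $x_l$ with $\chi'\in L^2$. For general $y\in X$, let $\chi^{(1)}(y)\le\ldots\le\chi^{(d)}(y)$ be the values of $\chi(x_l)$ on $p^{-1}(y)$. Then $\chi^{(n)}\in H^{1,2}(X)$ and
\[
\int|\nabla\chi^{(n)}|^2\,d\mu \le C\int\chi'(x)^2\,dx .
\]
\end{lemma}

\begin{proof}
Let $l=1$, say. The $\chi^{(n)}$ are bounded, and locally Lipschitz on the Zariski open set over which $p$ is a covering. Its complement has zero capacity. The sum of their energies equals
\[
\frac{\mathrm{const}}{V}\int\ii\,\partial\chi\wedge\bar\partial\chi\wedge p^*\omega
=
\frac{\mathrm{const}\cdot\varepsilon_1^2}{V}\int_{\Gamma_1\times\Gamma_2}\chi'(x_1)^2\,\omega_{22}
\le
C\,\frac{\varepsilon_1\varepsilon_2}{V}\int\chi'(x)^2\,dx . \qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:tight}
For every $\alpha>0$ there is an $\alpha'>0$ with the following property. If $l$ is long and $\nu(B)\ge\alpha$, then $\nu(B\cap\{x_l\in J\})\ge\alpha'$ for some arc $J$ of length one.
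\end{lemma}

\begin{proof}
Set $k:=2d+1$, fix a large integer $R$ and let $\alpha':=\alpha/(2k(2R+1))$. Consider the image of $\nu|_B$ under $x_l$ and assume that all unit arcs have mass less than $\alpha'$. Walking along the line or circle, we find $k$ arcs $J_n$ of mass $\alpha/2k$ with mutual distances at least $2R$.

Let $\chi_n:=\max(0,1-\dist(\cdot,J_n)/R)$ and $f_n:=\chi_n^{(d)}$. Then $\int f_n^2\,d\mu\ge\alpha/2kd$. Cauchy-Schwarz, the Poincar\'e inequality and Lemma~\ref{lem:energy} give
\[
\mu(f_n=0)\int f_n^2\,d\mu \le \Var(f_n) \le \frac CR .
\]
For $R$ large in terms of $\alpha$, it follows that $\mu(f_n\ne0)>1/2$ for all $n$. But the sets $\{\chi_n\ne0\}$ are disjoint, so at most $d$ of the $f_n$ are non-zero at a general point. This gives $k/2<d$, a contradiction.
\end{proof}

Set $Q_l:=\{0\le x_l\le1\}\subseteq\Gamma_l$ for long $l$, and $Q_l:=\Gamma_l$ for short $l$. Applying Lemma~\ref{lem:tight} once for each long index and translating the coordinates, we achieve
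\[
\nu(Q)\ge C^{-1},\qquad\qquad Q:=Q_1\times Q_2 .
\]
Let $\lambda=\lambda_1\otimes\lambda_2$ be the normalized Lebesgue measure on $Q$ and write $\nu|_Q=h\lambda$. The long coordinates define a map $x\colon Q\to[0,1]^r$, which sends $\lambda$ to Lebesgue measure.

\begin{lemma}
\label{lem:density}
We have $\int h^2\,d\lambda\le C$.
\end{lemma}

\begin{proof}
A Green function of a flat curve is
\[
G(\zeta) = \log\Bigl|2\sinh\frac\zeta2\Bigr|+\sum_{n\ge1}\log\bigl|(1-q^ne^{\zeta})(1-q^ne^{-\zeta})\bigr|-\frac{(\re\zeta)^2}{2\ell},
\]
where $q=e^{-\ell-\ii\vartheta}$, and only the first term is present for $\CC^*$. Looking at $|\re\zeta|\le\ell/2$, we see that $G-G_0$ has a universal Lipschitz constant, where $G_0(\zeta):=\log\min(1,\dist(\zeta,\Lambda))$. Point masses at the two ends of $\CC^*$ have the potentials $\pm\frac12\re\zeta$.

Let $v$ be the restriction of $\rho\circ p$ to a general coordinate curve $\Gamma_l$. By Construction~\ref{constr:compl}, its Laplacian on the completed curve is a signed measure of total variation at most $C\varepsilon_l$. Green's formula gives
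\[
v = v_0+G_0*\beta,
\]
where $v_0$ is $C\varepsilon_l$-Lipschitz and $\beta$ has total variation at most $C\varepsilon_l$.

The diameter of $Q_l$ is at most $C/\varepsilon_l$, so $v_0$ has bounded oscillation on $Q_l$. By Jensen's inequality, the $\lambda_l$-integral of $\exp(4|G_0*\beta|)$ is at most the supremum of the integrals of the translates of $\exp(C\varepsilon_l|G_0|)$. This is bounded, because $\varepsilon_l\to0$ and $Q_l$ has area at least one. Hence
\[
\iint e^{4|v(\zeta)-v(\zeta')|}\,d\lambda_l(\zeta)\,d\lambda_l(\zeta') \le C .
\]
Now pass from $(\zeta_1,\zeta_2)$ to $(\zeta_1',\zeta_2')$ via $(\zeta_1',\zeta_2)$ and apply Cauchy-Schwarz. We obtain $\int h^2d\lambda\cdot\int h^{-2}d\lambda\le C$. Finally, $\int h^{-2}d\lambda\ge(\int h\,d\lambda)^{-2}\ge d^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:collapse}]
We pass to subsequences freely.

\medskip

\noindent
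\emph{Step 1.} We show $\dim Z\ge r$. For long $l$, let $\chi_l:=\min(1,\dist(x_l,0))$, which equals $x_l$ on $Q$. For almost every $\zeta\in Q$, there are indices $n_l$ with $x_l(\zeta)=\chi_l^{(n_l)}(p(\zeta))$. Some choice of the $n_l$ works on a set $B\subseteq Q$ with $\nu(B)\ge C^{-1}$. Let $\Phi\colon X\to[0,1]^r$ have these functions $\chi_l^{(n_l)}$ as its components. Then
\[
d\cdot\Phi_*\mu \ge x_*(\nu|_B).
\]
The right hand side has mass at least $C^{-1}$, and by Lemma~\ref{lem:density} its density is bounded in $L^2([0,1]^r)$.

By Lemma~\ref{lem:energy} and Theorem~\ref{thm:rcd}~(iv), the maps $\Phi$ converge to an $H^{1,2}$-map $\Phi_\infty$ on $Z$, and $(\Phi_\infty)_*\mm$ has a non-zero absolutely continuous part. By Theorem~\ref{thm:rcd}~(i) and~(ii), this measure is concentrated on countably many Lipschitz images of subsets of $\RR^{\dim Z}$. Thus $\dim Z\ge r$.

\medskip

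\noindent
\emph{Step 2.} Let $f$ be a $1$-Lipschitz function on $\mathcal Z$, and let $\bar f\colon[0,1]^r\to\RR$ be the average of $f\circ p$ over the fibres of $x$. The derivative of $f\circ p$ along $\Gamma_l$ is at most $C\sqrt{\omega_{ll}}$, and
\[
\int\omega_{ll}\,d\lambda \le C\varepsilon_l^2\quad\text{for long }l,
\qquad\qquad
\int\omega_{ll}\,d\lambda \le C\varepsilon_l/\ell_l\quad\text{for short }l .
\]
A fibre of $x$ is a product of a circle of length $2\pi$ for each long index and the torus $\Gamma_l$ for each short one. The Poincar\'e constant of the latter is at most $C\ell_l^2$. Therefore
\[
\int|f\circ p-\bar f\circ x|^2\,d\lambda
\le
C\sum_{l\text{ long}}\varepsilon_l^2+C\sum_{l\text{ short}}\varepsilon_l\ell_l
\to 0 .
\]
Moreover $|\nabla\bar f|\le g$, where $g$ is the fibre average of $C\sum\sqrt{\omega_{ll}}/\varepsilon_l$, summed over the long indices. The function $g$ does not depend on $f$ and is bounded in $L^2$.

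\medskip

\noindent
\emph{Step 3.} We show $\dim Z\le r$. Apply Step~2 to the distance functions $f_n$ from a dense sequence of points of $\mathcal Z$. We may assume that each $\bar f_n$ converges in $L^2$ to some $F_n\in W^{1,2}([0,1]^r)$ and that $g$ converges weakly to $g_\infty$. Then $|\nabla F_n|\le g_\infty$. We may also assume that
\[
(x,p)_*\lambda\to\Pi,\qquad\qquad (x,p)_*(h\lambda)\to\Pi'
\]
as measures on $[0,1]^r\times\mathcal Z$. The first marginal of $(x,p)_*\lambda$ is always Lebesgue measure. So Step~2 implies that $f_n(y)=F_n(\xi)$ for $\Pi$-almost all $(\xi,y)$ and all $n$. Hence $\Pi$ is concentrated on the graph of a map $u\colon[0,1]^r\to\mathcal Z$. With the maximal function $g^*\in L^2$ of $g_\infty$, we have outside a null set
\[
\dist(u(\xi),u(\xi')) = \sup_n|F_n(\xi)-F_n(\xi')| \le C\,|\xi-\xi'|\,(g^*(\xi)+g^*(\xi')).
\]
So the second marginal of $\Pi$ is concentrated on a countable union $\Sigma$ of Lipschitz images of subsets of $\RR^r$.

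By Lemma~\ref{lem:density}, the measure $\Pi'$ is absolutely continuous with respect to $\Pi$. It has mass at least $C^{-1}$, and its second marginal is at most $d\cdot\mm$. Thus $\mm(\Sigma)>0$. Since $\mm$ is absolutely continuous with respect to $\mathcal H^{\dim Z}$, we obtain $\dim Z\le r$.
\end{proof}

\section{Reading off the dimension}
\label{sec:proofs}

We combine the preceding sections to prove the results of the introduction.

\begin{proof}[Proof of Theorems~\ref{thm:main1} and~\ref{thm:JK}]
A sparse sequence has $V\to0$ by Theorem~\ref{thm:charts}. So exactly one row applies. The first row is Theorem~\ref{thm:rcd}~(iii). In the second row, the same result gives $\dim Z\le3$, and Proposition~\ref{prop:pencil}, applied to a subsequence, gives $\dim Z\ge3$.

Let the sequence be sparse and take the charts of Theorem~\ref{thm:charts}. The first index is always long. If $X$ is nodal, then $\ell_2=\infty$ and $j(X)=\infty$. If $X$ is elliptic, then the $q$-expansion of the $j$-function gives $\log(2+|j(X)|)=\ell_2+O(1)$, and $\varepsilon_2=C\sqrt V$. In both cases,
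\[
\varepsilon_2\ell_2\to0
\quad\Longleftrightarrow\quad
\sqrt V\,\log(2+|j(X)|)\to0 .
\]
Now Theorem~\ref{thm:collapse}, applied to a suitable subsequence, gives the last two rows. An $\mathrm{RCD}(1,4)$ space of essential dimension one is an interval~\cite{KL}. Theorem~\ref{thm:JK} follows with Examples~\ref{ex:1} and~\ref{ex:2}.
\end{proof}

\begin{example}
The $\CC^*$-surfaces $V(zt-g(x,y))\subseteq\PP_{1,1,k,k}$, where $g$ is a form of degree $2k$ with distinct roots, are K\"ahler-Einstein~\cite{LP}. They have $V=8/k$ and $P_1\ge3$. So their limits are three-dimensional.

Next, let the roots of unity of order $k^2+1$ act on $\PP_1\times\PP_1$ with weights $(1,k)$. Then $P_m$ of the quotient counts the pairs $(b_1,b_2)\in[-m,m]^2$ of integers with $k^2+1\mid b_1+kb_2$. Thus $P_m=1$ for $m<k$. The toric boundary shows that these surfaces are nodal, and the limits are two-dimensional.
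\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
For~(i), we have to show that elliptic members of a sparse sequence admit no effective $\CC^*$-action. Such an action would preserve the unique $N$-complement $D$. In the notation of the proof of Theorem~\ref{thm:charts}, it would induce actions on $X_1$ and $X_2$, and a finite cover of $\CC^*$ would act on $W$ and preserve $\tilde E$. It would then fix the elliptic curve $\tilde E$ pointwise. But the fixed point curves of a smooth rational $\CC^*$-surface are rational.

We turn to~(ii). After rescaling $X$ by a universal factor, $\pi\colon S_X\to X$ is a Riemannian submersion. Its fibres are the orbits of an isometric circle action and have length at most $C$. It sends the normalized volume $\mu_S$ to $\mu$. By Lemma~\ref{lem:moser}, the section $s$ of Construction~\ref{constr:compl}, normalized in $L^2$, defines a uniformly bounded and uniformly Lipschitz function $\hat s$ on $S_X$ with
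\[
\int|\hat s|^2\,d\mu_S=1,\qquad\qquad \hat s(e^{\ii\vartheta}y)=e^{\ii N\vartheta}\hat s(y).
\]
Let $|\hat s(y)|\ge1/4$ and let $t>0$ be small. Then $C/t$ rotated copies of $B_t(y)$ cover $\pi^{-1}(B_{t/2}(\pi(y)))$. On the other hand, the values of $\hat s$ show that $\pi^{-1}(B_t(\pi(y)))$ contains $1/(Ct)$ disjoint rotated copies. Together with volume doubling, this gives
\[
C^{-1}t\,\mu(B_t(\pi(y))) \le \mu_S(B_t(y)) \le Ct\,\mu(B_t(\pi(y))).
\]
The maps $\pi$ and $\hat s$ subconverge, and these inequalities pass to the limit on $\{|\hat s|\ge1/2\}$, which has positive measure. Comparing exponents for $t\to0$ by means of Theorem~\ref{thm:rcd}~(i) gives the assertion.
\end{proof}

\end{document}
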